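\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\lin}{{\mathrm{lin}}}
\newcommand{\tip}{{\mathrm{tip}}}
\newcommand{\bulk}{{\mathrm{bulk}}}
\newcommand{\nn}{\mathsf n}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Sharp integral means of whole-plane SLE]{Sharp integral means of whole-plane SLE\\ for complex exponents}
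\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to multiplicative constants, the average integral means of $|f'(z)^p(z/f(z))^q|$ for the whole-plane SLE$_\kappa$ map $f$, for all $\kappa>0$, all complex $p,q$ and any drift. This proves the form of the generalized spectrum conjectured in Refs.~\cite{DHLZ,DHNZ}, and identifies all logarithmic corrections, in particular those left open for bounded whole-plane SLE in Ref.~\cite{BDZ}. We also compute the almost sure bulk spectrum for all complex exponents.
\end{abstract}
\maketitle

\section{Introduction}

The integral means spectrum of a conformal map measures the growth of the moments of its derivative near the boundary, and so encodes the multifractal structure of harmonic measure. With a complex exponent it also describes how the boundary spirals. For Schramm--Loewner Evolution (SLE), the bulk spectrum was predicted by Duplantier \cite{Dup}, the tip spectrum by Hastings \cite{Has}, and the joint spectrum of harmonic measure and rotation by Duplantier and Binder \cite{DB}.

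The rigorous study of the \emph{average} spectrum was started by Beliaev and Smirnov \cite{BS} and was completed, for bounded whole-plane SLE and real exponents, by Beliaev, Duplantier and Zinsmeister \cite{BDZ}. The unbounded version, considered in Refs.~\cite{DNNZ,LY}, has a further phase due to the point at infinity. Duplantier, Ho, Le and Zinsmeister \cite{DHLZ} placed both versions in a family of mixed moments indexed by $(p,q)\in\R^2$. They conjectured a diagram with four phases, and proved it in three of them and in part of the fourth. Ho \cite{Ho} enlarged this part, but the rest of the fourth phase, which contains the high derivative moments of the unbounded map, remained open. For complex $p,q$ and a driving function with drift, the fourth spectrum was predicted by Duplantier, Han, Nguyen and Zinsmeister \cite{DHNZ} using Liouville quantum gravity, and checked there on an integrable complex parabola.

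The purpose of this work is to settle the problem for all values of the parameters, and to find the exact order of magnitude of the integral means. From Ref.~\cite{BDZ} we take the idea of adding two trial functions. We show that no hypergeometric factor is needed in this sum, and that it then gives two-sided bounds without logarithmic loss on an open set of parameters. Convexity in $p$ and $q$ carries such bounds to other parameters, and the remaining cases reduce to a one-dimensional diffusion.

Let us also recall what is known \emph{almost surely}. Johansson Viklund and Lawler \cite{JVL} found the tip spectrum, and Gwynne, Miller and Sun \cite{GMS} found the bulk spectrum for real exponents by means of imaginary geometry. Ref.~\cite{GMS} also reports an announced proof by Binder and Duplantier of the average complex bulk and tip spectra of chordal SLE. In Section~\ref{sec:as} we obtain the almost sure bulk spectrum for complex exponents, using the reverse Loewner flow only.

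\subsection{Definitions and Statements}

\begin{definition}
Let $\kappa>0$, $a\in\R$ and $\lambda(t)=\exp i(\sqrt\kappa B_t+at)$, where $B$ is a standard Brownian motion. For $z$ in the unit disc $\D$, let
\begin{equation}\label{eq:flow}
\partial_t\varphi_t(z)=\varphi_t(z)\frac{\varphi_t(z)+\lambda(t)}{\varphi_t(z)-\lambda(t)},\qquad \varphi_0(z)=z.
\end{equation}
The (interior) whole-plane SLE$_\kappa$ map with drift $a$ is $f=\lim_{t\to\infty}e^t\varphi_t$.
\end{definition}

The limit exists and is univalent, and $f=f_t\circ\varphi_t$, where $(f_t)$ is the Loewner chain driven by $\lambda$ \cite[Chapter 6]{Pom}. The point $z=1$ corresponds to the tip. For $p,q\in\C$ put
$$
G(z)=\E\left|f'(z)^p\,\big(z/f(z)\big)^q\right|,
$$
with the branches of $\log f'$ and $\log(f/z)$ that vanish at $0$. The bounded, or exterior, map of Refs.~\cite{BS,BDZ} is $\hat f(\zeta)=1/f(1/\zeta)$. Since $\E|\hat f'(\zeta)^p|=G(1/\zeta)$ for $q=2p$, it is a special case.

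Taking square roots with non-negative real part, define
$$
\alpha_0=\frac{4+\kappa-\sqrt{(4+\kappa)^2-8\kappa p}}{2\kappa},\qquad
\alpha_1=\frac{1-ia+\sqrt{(1-ia)^2+2\kappa(p-q)}}{\kappa},
$$
$$
\gamma_j=\Re\alpha_j,\qquad \gamma_\lin=\frac1\kappa+\frac14,\qquad \mu_0=\gamma_\lin-\gamma_0,\qquad \mu_1=\gamma_1-\gamma_\lin .
$$
The four spectra are
$$
\beta_\lin=\Re p-\frac{(4+\kappa)^2}{16\kappa},\qquad \beta_j=\beta_\lin+\kappa\mu_j^2\quad(j=0,1),\qquad \beta_\tip=\beta_0-2\gamma_0-1 .
$$
Two exponents $\beta_*$ and $\nu$ are given by the following table.
$$
\begin{array}{l|c|c}
\text{parameters}&\beta_*&\nu\\ \hline
\mu_0>\max(\mu_1,0)&\beta_0&0\\
\mu_1>\max(\mu_0,0)&\beta_1&0\\
\mu_0=\mu_1>0&\beta_0=\beta_1&1\\
\mu_0=\mu_1=0&\beta_\lin&0\\
\min(\mu_0,\mu_1)<0=\max(\mu_0,\mu_1)&\beta_\lin&-1/2\\
\max(\mu_0,\mu_1)<0&\beta_\lin&-3/2
\end{array}
$$
We write $X\lesssim Y$ if $X\le cY$ with $c$ independent of $z$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The constants may depend on $\kappa,a,p,q$. Our main result is

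\begin{theorem}\label{thm:main}
Let $\kappa>0$, $a\in\R$ and $p,q\in\C$. Write $z=re^{i\theta}$ and $y=1-r^2=e^{-L}$. The following hold for $L\ge1$.

i) For every $\delta>0$, we have $G(z)\asymp y^{-\beta_*}L^\nu$ on the set $|1-z|\ge\delta$.

ii) The average integral means satisfy
$$
\int_0^{2\pi}G(re^{i\theta})\,d\theta\asymp y^{-\beta_*}L^{\nu}+\mathcal T,\qquad
\mathcal T=\begin{cases}0,&\gamma_0>-1/2,\\ y^{-\beta_0}L,&\gamma_0=-1/2,\\ y^{-\beta_\tip},&\gamma_0<-1/2.\end{cases}
$$
Hence the average generalized spectrum is $\beta_*$ if $\gamma_0\ge-1/2$, and $\max(\beta_*,\beta_\tip)$ otherwise.

iii) If $\mu_0>0$ and $\mu_1<\mu_0+2/\kappa$, then, uniformly in $\theta$,
$$
G(z)\asymp y^{-\beta_0}|1-z|^{2\gamma_0}+\chi\,y^{-\beta_1}|1-z|^{2\gamma_1},
$$
where $\chi$ is $0$, $L$ or $1$ according as $\mu_1<\mu_0$, $\mu_1=\mu_0$ or $\mu_1>\mu_0$.
\end{theorem}

For real $p,q$ and $a=0$, Statement \emph{ii)} proves the conjecture of Ref.~\cite{DHLZ} in the whole plane. The five transition lines found there lie on the loci $\mu_0=0$, $\mu_1=0$, $\mu_0=\mu_1$, $\gamma_0=-1/2$ and $\beta_\tip=\beta_1$. In general,
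$$
\beta_1=\Re p+\frac{R^2-1}{\kappa}-\frac{1+R}2,\qquad R=\Re\sqrt{(1-ia)^2+2\kappa(p-q)},
$$
which is the prediction of Ref.~\cite[Section 2.3]{DHNZ}.\footnote{The arXiv version of that paper prints $1+ia$ in this formula. The sign matters only if $a\ne0$ and $p-q\notin\R$. The sign given here is the one that recovers, as $\kappa\to0$, the spectrum of the logarithmic spiral computed there.}

\begin{corollary}\label{cor}
Let $a=0$ and $p\in\R$.

i) Let $\bar\beta(p)$ be $\beta_\tip$ for $p\le t_2=-1-3\kappa/8$, $\beta_0$ for $t_2\le p\le t_3=3(4+\kappa)^2/32\kappa$, and $\beta_\lin$ for $p\ge t_3$. As $r\to1^+$,
$$
\int_0^{2\pi}\E|\hat f'(re^{i\theta})|^p\,d\theta\asymp(r-1)^{-\bar\beta(p)}\,|\log(r-1)|^{\bar\nu},
$$
where $\bar\nu=1$ at $t_2$, $\bar\nu=-1/2$ at $t_3$, $\bar\nu=-3/2$ for $p>t_3$, and $\bar\nu=0$ otherwise. Moreover, Theorem~\ref{thm:main} iii) applies to $\hat f$ for all $p<t_3$.

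ii) Let $p^*$ be the value of $p$ at which $\mu_0=\mu_1$ for $q=0$. For every $p>p^*$,
$$
\int_0^{2\pi}\E|f'(re^{i\theta})|^p\,d\theta\asymp(1-r)^{-3p+\frac12+\frac12\sqrt{1+2\kappa p}},\qquad r\to1^-.
$$
\end{corollary}

The exponent $\bar\beta$ is that of Ref.~\cite{BDZ}. The last assertion of \emph{i)} confirms the belief, expressed there in a footnote, that the logarithmic factors in the bounds for low moments can be removed. The exponent in \emph{ii)} was established for $p\le(6+\kappa)(2+\kappa)/8\kappa$ in Ref.~\cite{Ho}.

To state the almost sure result, let $\D_\delta=\{z\in\D:|1-z|\ge\delta,\ |\log(f(z)/z)|\le1/\delta\}$. This removes the tip and the point at infinity, and makes $q$ irrelevant. In the spirit of Ref.~\cite{GMS}, set
$$
\beta^\bulk_f(p)=\sup_{\delta>0}\ \limsup_{r\to1^-}\frac{\log\int_0^{2\pi}|f'(re^{i\theta})^p|\,\one_{\D_\delta}(re^{i\theta})\,d\theta}{-\log(1-r)} .
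$$

\begin{theorem}\label{thm:as}
Let $\kappa>0$, $a\in\R$, and $b(p)=\beta_\lin+\kappa\max(\mu_0,0)^2$. Almost surely, for all $p\in\C$,
$$
\beta_f^\bulk(p)=\inf_{0<\tau\le1}\frac{1+b(\tau p)}{\tau}-1 .
$$
\end{theorem}

Thus the almost sure spectrum equals $\beta_0=\frac\kappa2|\alpha_0|^2$ near $p=0$, and along each ray it becomes linear once its tangent meets the vertical axis at $-1$. For real $p$ this is the formula of Ref.~\cite[Corollary 1.9]{GMS}. We do not treat the almost sure contributions of the tip and of the point at infinity.

\section{Differential operator}

It is convenient to use the parameters $p$ and $m=p-q$, and to write $G=G_{p,m}=\E|(zf'/f)^p(f/z)^m|$. Put
$$
x=-\log|1-z|,\qquad w=\frac z{1-z},\qquad P=1+2\Re w=\frac{y}{|1-z|^2}.
$$
Then $-\log2\le x\le L+\log 2$. All estimates in Sections 2--5 refer to $L\ge1$, where $|w|\asymp e^x$.

By Eq.~\eqref{eq:flow}, $z_t=\varphi_t(z)/\lambda(t)$ is a diffusion in $\D$ with generator
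$$
\mathcal A=\frac\kappa2\partial_\theta^2-a\partial_\theta+\mathcal F,\qquad \mathcal F=-(1+2w)z\partial-(1+2\bar w)\bar z\bar\partial .
$$
With $w_t=w(z_t)$, the same equation gives $\log(f(z)/z)=-2\int_0^\infty w_t\,dt$ and $\log(zf'(z)/f(z))=-2\int_0^\infty w_t(1+w_t)\,dt$. Hence
\begin{equation}\label{eq:FK}
G(z)=\E\exp\int_0^\infty V(z_t)\,dt,\qquad V=-2\Re\big[pw(1+w)+mw\big].
\end{equation}
By the distortion theorems, $G\asymp1$ on compact subsets of $\D$. The quantity $L(z_t)$ decreases at rate $2|w_t|^2$, so we normalize the Beliaev--Smirnov operator as
$$
\Lambda=\frac{\mathcal A+V}{2|w|^2}.
$$

\begin{lemma}\label{lem:comp}
Let $\mathcal O$ be an open subset of $\{L>1\}$. Let $\Psi>0$ be $C^2$ near $\overline{\mathcal O}\cap\D$, with $|\Lambda\Psi|\lesssim L^{-2}\Psi$ in $\mathcal O$. If $G\lesssim\Psi$ on $\partial\mathcal O\cap\D$, then $G\lesssim \Psi$ in $\mathcal O$. The same holds for $\gtrsim$.
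\end{lemma}

\begin{proof}
Let $T$ be the exit time of $z_t$ from $\mathcal O$. It is bounded, and $|z_t|\le|z|$. By It\^o's formula,
$$
\Psi(z_t)\exp\int_0^t\Big(V-2|w|^2\frac{\Lambda\Psi}{\Psi}\Big)(z_s)\,ds,\qquad t\le T,
$$
is a bounded martingale. The integral of the second term is bounded by a constant times $\int_1^\infty L^{-2}dL$. So $\Psi(z)\asymp\E[\Psi(z_T)\exp\int_0^TV]$. On the other hand, $G(z)=\E[G(z_T)\exp\int_0^TV]$ by Eq.~\eqref{eq:FK} and the strong Markov property.
\end{proof}

We use trial functions of the type found in Refs.~\cite{DNNZ,DHLZ,DHNZ}. For $\alpha=\gamma+i\eta$, let
$$
\Psi_\alpha=y^{-\beta(\gamma)}\big|(1-z)^{2\alpha}\big|,\qquad
\beta(\gamma)=\kappa\gamma^2-\Big(2+\frac\kappa2\Big)\gamma+\Re p=\beta_\lin+\kappa(\gamma-\gamma_\lin)^2 .
$$
Since $\arg(1-z)$ is bounded, $\Psi_\alpha\asymp y^{-\beta(\gamma)}|1-z|^{2\gamma}$. Let also
$$
C(\alpha)=-\frac\kappa2\alpha^2+\Big(2+\frac\kappa2\Big)\alpha-p,\qquad A(\alpha)=-\frac\kappa2\alpha^2+(1-ia)\alpha+m .
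$$
Then $C(\alpha_0)=A(\alpha_1)=0$ and $\Re C(\alpha)=\frac\kappa2|\alpha|^2-\beta(\gamma)$.

\begin{lemma}\label{lem:action}
We have $\Lambda\Psi_\alpha/\Psi_\alpha=\Re\big[(C(\alpha)P-A(\alpha))/\bar w\big]$.
\end{lemma}

\begin{proof}
For $h=|(1-z)^{2\alpha}|$ we have $z\partial\log h=-\alpha w$, $\partial_\theta\log h=2\Im(\alpha w)$ and $\partial_\theta^2\log h=2\Re[\alpha w(1+w)]$. Using $4(\Im\alpha w)^2=2|\alpha w|^2-2\Re(\alpha w)^2$, we obtain
$$
(\mathcal A+V)h/h=2\Re\big[C(\alpha)w(1+w)-A(\alpha)w\big]+\kappa|\alpha|^2|w|^2 .
$$
The factor $y^{-\beta(\gamma)}$ adds $-2\beta(\gamma)|w|^2$. Since $\kappa|\alpha|^2-2\beta(\gamma)=2\Re C(\alpha)$, the total is $2\Re[w(C(\alpha)P-A(\alpha))]$.
\end{proof}

Writing $\Psi_j=\Psi_{\alpha_j}$, we deduce
\begin{equation}\label{eq:err}
|\Lambda\Psi_0|\lesssim e^{-x}\Psi_0,\qquad |\Lambda\Psi_1|\lesssim e^{x-L}\Psi_1 .
\end{equation}
We also record that
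\begin{equation}\label{eq:ratio}
\Psi_1/\Psi_0\asymp\exp\big[2(\mu_0+\mu_1)(\vartheta L-x)\big],\qquad \vartheta=\frac\kappa2(\mu_1-\mu_0).
\end{equation}

Next we vary the parameters. The function $\Re\sqrt\zeta=\sqrt{(\Re\zeta+|\zeta|)/2}$ is non-decreasing in $\Re\zeta$. So, as $\Re p$ runs through $\R$, $\mu_0$ decreases continuously from $+\infty$ to $-\gamma_\lin$. As $\Re m$ runs through $\R$, $\mu_1$ increases continuously from $-1/4$ to $+\infty$. Here the imaginary parts are kept fixed, and the monotonicity need not be strict.

\begin{lemma}\label{lem:convex}
For $s\in\R$, let $N_s$ denote either $y^sG_{p+s,m}$ or $G_{p,m-s}$. Then $N_s\lesssim N_{s_0}$ for $s\ge s_0$. If $s_0<s_1$ and $N_{s_0}\asymp N_{s_1}$ on a set $E\subset\D$, then $N_s\asymp N_{s_0}$ on $E$ for all $s\ge s_0$.
\end{lemma}

\begin{proof}
We have $N_s=\E[XY^s]$, where $X>0$ and $Y$ is $y|zf'/f|$ or $|z/f|$. In both cases $Y\le4$ by Koebe's theorems, which gives the first assertion, and the second one for $s\le s_1$. For $s>s_1$, H\"older's inequality gives $N_{s_1}\le N_{s_0}^{1-t}N_s^t$ with $t=(s_1-s_0)/(s-s_0)$, whence $N_s\gtrsim N_{s_0}$ on $E$.
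\end{proof}

In other words, a two-sided estimate for $y^{\Re p}G$ that is the same for two values of $\mu_0$ persists for all smaller values, and likewise for $\mu_1$.

\section{Mixing the two solutions}

By Eq.~\eqref{eq:err}, $\Psi_0$ is a good approximate solution near the tip and $\Psi_1$ is one away from it. If each function dominates the other where its own error is small, their sum is a good approximate solution everywhere.

\begin{proposition}\label{pr:sum}
If $|\mu_0|<\mu_1<\mu_0+2/\kappa$, then $G\asymp\Psi_0+\Psi_1$.
\end{proposition}

\begin{proof}
The hypothesis means that $\mu_0+\mu_1>0$ and $0<\vartheta<1$. Below, $\varepsilon$ is a small positive constant. If $x\ge\vartheta L/2$, then $e^{-x}\le y^\varepsilon$. If $x<\vartheta L/2$, then $\Psi_0\lesssim y^\varepsilon\Psi_1$ by Eq.~\eqref{eq:ratio}. Similarly, $e^{x-L}\le y^\varepsilon$ if $x\le(1+\vartheta)L/2$, and $\Psi_1\lesssim y^\varepsilon\Psi_0$ otherwise. As $e^{-x}$ and $e^{x-L}$ are bounded, Eq.~\eqref{eq:err} yields
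$$
|\Lambda(\Psi_0+\Psi_1)|\lesssim y^\varepsilon(\Psi_0+\Psi_1).
$$
Apply Lemma~\ref{lem:comp} in $\{L>1\}$.
\end{proof}

Let $\mathcal H=\{x\ge L/2\}=\{P\ge1\}$. This is the horodisc $|z-\frac12|\le\frac12$.

\begin{proposition}\label{pr:horo}
If $\mu_0>-1/(2\kappa)$ and $\mu_1<\mu_0+1/\kappa$, then $G\asymp\Psi_0$ in $\mathcal H$.
\end{proposition}

\begin{proof}
The interval $(\max(|\mu_0|,\mu_1),\ \mu_0+1/\kappa)$ is not empty. Increase $\Re m$ so that the new value of $\mu_1$ lies in it. Then Proposition~\ref{pr:sum} applies with $\vartheta<1/2$, so $G\asymp\Psi_0$ in $\mathcal H$ by Eq.~\eqref{eq:ratio}. The function $\Psi_0$ does not depend on $m$. Using two such values of $m$, we conclude by Lemma~\ref{lem:convex}.
\end{proof}

\section{Boundary solutions and their extension}

It remains to estimate $G$ in $\Omega=\{L>1,\ P<1\}$. There $\Lambda$ is close to a heat operator in one space variable, with $L$ in the role of time.

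\subsection{The boundary operator}
Define $u$ by $\sinh u=2\Im w$. In $\overline\Omega$ we have $4|w|^2=\cosh^2u-2P+P^2$ and $P/|w|^2\asymp y$. Therefore
\begin{equation}\label{eq:u}
|u|=x+O(1),\qquad 4|w|^2=(1+O(y))\cosh^2u,\qquad P/\cosh u=O(\sqrt y).
\end{equation}

\begin{lemma}\label{lem:bdry}
Let $\alpha=\gamma+i\eta$ be such that $A(\alpha)$ is real, and let $U=U(u,L)$ be $C^2$. In $\Omega$,
\begin{multline*}
\frac{\Lambda(\Psi_\alpha U)}{\Psi_\alpha}=\frac\kappa4U_{uu}+\Big[\kappa(\gamma_\lin-\gamma)\tanh u+\frac{a+\kappa\eta}{\cosh u}\Big]U_u+\frac{2A(\alpha)}{\cosh^2u}U-U_L\\
+O(\sqrt y)\big(|U|+|U_u|+|U_{uu}|\big).
\end{multline*}
\end{lemma}

\begin{proof}
The function $\zeta=1+2w=P+i\sinh u$ satisfies $z\partial\zeta=(\zeta^2-1)/2$. This gives $\partial_\theta P=-P\sinh u$ and
$$
\partial_\theta u=-\frac{\cosh u}2+\frac{P^2}{2\cosh u},\qquad
\partial_\theta^2u=\frac{\sinh u\cosh u}4+O(P^2),\qquad
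\mathcal Fu=\frac{\sinh u\cosh u}2+O(P^2).
$$
Moreover, $\partial_\theta\log\Psi_\alpha=\gamma\sinh u+\eta(P-1)$. Insert these in
$$
\frac{\Lambda(\Psi_\alpha U)}{\Psi_\alpha}=\frac{\frac\kappa2(\partial_\theta u)^2U_{uu}+\big[\frac\kappa2\partial_\theta^2u+(\kappa\partial_\theta\log\Psi_\alpha-a)\partial_\theta u+\mathcal Fu\big]U_u}{2|w|^2}-U_L+\frac{\Lambda\Psi_\alpha}{\Psi_\alpha}U,
$$
and use Eq.~\eqref{eq:u}. For the last term, use Lemma~\ref{lem:action} and $\Re(1/\bar w)=-2\cosh^{-2}u+O(y)$.
\end{proof}

We now remove the potential term. For $\alpha$ as below, put
$$
\varpi(u)=\exp\Big(\frac4\kappa(a+\kappa\eta)\arctan\sinh u\Big).
$$
This function tends to positive limits at $\pm\infty$, with error $O(e^{-|u|})$.

If $\mu_1\ge0$, take $\alpha=\alpha_1$ and set $\Phi=\Psi_1$, $\nn=\varpi\cosh^{-4\mu_1}u$.

If $\mu_1<0$, choose $s>0$ such that $\mu_1$ vanishes when $m$ is replaced by $m+s$, and let $\alpha$ be the corresponding value of $\alpha_1$. Then $\gamma=\gamma_\lin$ and $A(\alpha)=-s$. Let $\phi$ solve
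$$
(\varpi\phi')'=\frac{8s}{\kappa}\,\frac{\varpi\phi}{\cosh^2u},\qquad\phi(0)=1,\quad\phi'(0)=0 .
$$
The function $\varpi\phi'$ is strictly increasing, so $1\le\phi\lesssim1+|u\varpi\phi'|$, and Gronwall's inequality shows that $\varpi\phi'$ is bounded. Hence $\phi=c_\pm(|u|+b_\pm)+O(e^{-|u|})$ at $\pm\infty$ with $c_\pm>0$, and $\phi',\phi''$ are bounded. Set $\Phi=\Psi_\alpha\phi(u)$ and $\nn=\varpi\phi^2$.

In both cases, Lemma~\ref{lem:bdry} gives
$$
\frac{\Lambda(\Phi U)}{\Phi}=\mathcal NU+O(\sqrt y)\big(|U|+|U_u|+|U_{uu}|\big),\qquad \mathcal NU=\frac{\kappa}{4\nn}(\nn U_u)_u-U_L .
$$
Call $U>0$ \emph{admissible} if $|U_u|+|U_{uu}|\lesssim U$ and $|\mathcal NU|\lesssim L^{-2}U$ in $\Omega$. The part of $\partial\Omega$ on which $L=1$ is compact, so Lemma~\ref{lem:comp} has the following consequence.

\begin{lemma}\label{lem:ext}
If $U$ is admissible, then each of the bounds $G\lesssim\Phi U$ and $G\gtrsim\Phi U$ extends from the horocycle $\partial\mathcal H$ to $\Omega$.
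\end{lemma}

\subsection{The bulk phase}

\begin{proposition}\label{pr:bulk}
Let $\mu_0>0$. If $\mu_1<\mu_0$, then $G\asymp\Psi_0$. If $\mu_1=\mu_0$, then $G\asymp\Psi_0+L\Psi_1$.
\end{proposition}

\begin{proof}
In $\mathcal H$ both statements follow from Proposition~\ref{pr:horo} and Eq.~\eqref{eq:ratio}.

Suppose that $0\le\mu_1<\mu_0$, and let $j$ solve
$$
(\nn j')'=4(\mu_0^2-\mu_1^2)\,\nn j,\qquad j(0)=1,\quad j'(0)=0 .
$$
Then $j\ge1$. At $+\infty$ the coefficients of this equation converge exponentially fast, and the limiting characteristic roots are $r_\pm=2(\mu_1\pm\mu_0)$. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, there is a basis of solutions with $(j,j')\sim e^{r_\pm u}(1,r_\pm)$. Since $r_-<0$ and $j\ge1$, our solution has a non-zero growing component. The same applies at $-\infty$, so $j\asymp e^{2(\mu_0+\mu_1)|u|}$ and $|j'|+|j''|\lesssim j$. Thus $U=e^{\kappa(\mu_0^2-\mu_1^2)L}j(u)$ is admissible, with $\mathcal NU=0$. By Eq.~\eqref{eq:ratio}, $\Phi U\asymp\Psi_0$ in $\overline\Omega$, and Lemma~\ref{lem:ext} gives $G\asymp\Psi_0$. Lemma~\ref{lem:convex} extends this to $\mu_1<0$.

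If $\mu_1=\mu_0$, let $j$ solve $(\nn j')'=4\nn/\kappa$ with $j(0)=j'(0)=0$. As $\nn\asymp e^{-4\mu_0|u|}$, we have $1+j\asymp e^{4\mu_0|u|}$ and $|j'|+|j''|\lesssim1+j$. So $U=L+j(u)$ is admissible, and $\Phi U\asymp L\Psi_1+\Psi_0$. Apply Lemma~\ref{lem:ext} again.
\end{proof}

\subsection{The linear phase}

\begin{proposition}\label{pr:lin}
Let $\mu_0,\mu_1\le0$. Then $G\lesssim y^{-\beta_\lin}L^\nu$ everywhere, and $G\asymp y^{-\beta_\lin}L^\nu$ on each set $|1-z|\ge\delta$.
\end{proposition}

\begin{proof}
Put $d=1$ if $\mu_1=0$, and $d=3$ if $\mu_1<0$. Let $\psi=y^{-\beta_\lin}|1-z|^{2\gamma_\lin}$. Then $\Phi\asymp\psi\,(1+|x|)^{(d-1)/2}$ in $\overline\Omega$. Also $|\nn'/\nn|\lesssim(1+|u|)^{-1}$, and at $\pm\infty$ the weight $\nn$ is a constant multiple of $(|u|+b_\pm)^{d-1}(1+O(e^{-|u|}))$.

We first build an approximate heat kernel. Define $D\ge0$ by $(\nn D')'=2d\,\nn$ and $D(0)=D'(0)=0$. One integration gives $|D'|=2(|u|+b'_\pm)+O(u^{-2})$ for some constants $b'_\pm$, and a second one gives $D=(|u|+b'_\pm)^2+O(1)$. Hence $D'^2/4-D$ is bounded, and so is $D''=2d-D'\nn'/\nn$. The function
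$$
H(u,L)=L^{-d/2}\exp\Big(-\frac{D(u)}{\kappa L}\Big)\qquad\text{satisfies}\qquad \frac{\mathcal NH}{H}=\frac{D'^2/4-D}{\kappa L^2}.
$$
Since $|u|\lesssim L$ in $\Omega$, the functions $H(u,L+s)$ are admissible, uniformly in $s\ge0$. Therefore so are the positive superpositions of them used below.

\emph{Case 1: $\mu_0=0$.} Proposition~\ref{pr:horo} gives $G\asymp\psi$ in $\mathcal H$. If $d=1$, take $U=1$ to obtain $G\asymp\psi$ everywhere. If $d=3$, take
$$
U=\int_0^\infty H(u,L+s)\,ds\asymp(L+D)^{-1/2}.
$$
On the horocycle $\Phi U\asymp\psi$, so $G\asymp\psi\,(1+|x|)/(\sqrt L+|x|)$ by Lemma~\ref{lem:ext}. As $\gamma_\lin>0$, this gives the claim with $\nu=0$ and $\nu=-1/2$, respectively.

\emph{Case 2: $-1/(2\kappa)<\mu_0<0$.} Now $\nu=-d/2$, and $\varepsilon=-\mu_0-\kappa\mu_0^2$ lies in $(0,1/(4\kappa))$. By Proposition~\ref{pr:horo}, $G\asymp\psi e^{\kappa\mu_0^2L+2\mu_0x}$ in $\mathcal H$. So $G\lesssim\psi e^{-\varepsilon L}$ in $\mathcal H$, and the two sides are comparable on the horocycle. Let
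$$
U=\int_0^\infty e^{-\varepsilon s/2}H(u,L+s^2)\,ds\lesssim L^{-d/2}.
$$
On the horocycle $D=L^2/4+O(L)$. There $H\asymp L^{-d/2}e^{-L/(4\kappa)}$, while the range $L\le s\le L+1$ shows that $U\gtrsim L^{-d}e^{-\varepsilon L/2}$. Thus $\Phi H\lesssim G\lesssim\Phi U$ on the horocycle, and hence in $\Omega$. These bounds give the claim, because $H\asymp L^{-d/2}$ for bounded $u$.

\emph{Case 3: $\mu_0\le-1/(2\kappa)$.} For fixed $m$, the bounds of Case 2 for $y^{\Re p}G$ do not depend on $p$. The claim follows from Lemma~\ref{lem:convex}.
\end{proof}

\section{Phase transitions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement \emph{iii)} is contained in Propositions~\ref{pr:sum} and \ref{pr:bulk}. The integral $\int|1-re^{i\theta}|^{2\gamma}d\theta$ is comparable to $1$, $L$ or $y^{2\gamma+1}$, according as $\gamma>-1/2$, $\gamma=-1/2$ or $\gamma<-1/2$. Since $\gamma_1>0$, this gives
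$$
\int_0^{2\pi}\Psi_0\,d\theta\asymp y^{-\beta_0}+\mathcal T,\qquad\int_0^{2\pi}\Psi_1\,d\theta\asymp y^{-\beta_1}.
$$
So \emph{i)} and \emph{ii)} hold whenever one of Propositions~\ref{pr:sum}, \ref{pr:bulk} and \ref{pr:lin} applies. The remaining parameters are
$$
\mu_1>0,\qquad\mu_0\le\mu_c:=\max(-\mu_1,\ \mu_1-2/\kappa).
$$
Note that $-\gamma_\lin<\mu_c<\mu_1$. Keeping $m$ fixed, decrease $\Re p$ so that the new value $\mu_0'=\gamma_\lin-\gamma_0'$ lies in $(\mu_c,\mu_1)$. For all these new parameters, Proposition~\ref{pr:sum} gives the same estimate for $y^{\Re p}G$ on $|1-z|\ge\delta$. Lemma~\ref{lem:convex} then proves \emph{i)}, and so $\int G\,d\theta\gtrsim y^{-\beta_1}$. It also gives, everywhere,
$$
G\lesssim y^{-\beta(\gamma_0')}|1-z|^{2\gamma_0'}+\Psi_1 .
$$
Here $\beta(\gamma_0')<\beta_1$, and
\begin{equation}\label{eq:tipdiff}
\big(\beta(\gamma_0')-2\gamma_0'\big)-(\beta_1-2\gamma_1)=(\mu_0'+\mu_1)\big(2-\kappa(\mu_1-\mu_0')\big)
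\end{equation}
tends to $0$ as $\mu_0'\downarrow\mu_c$. For $\mu'_0$ close to $\mu_c$ we therefore have $\beta(\gamma_0')-2\gamma_0'-1<\beta_1$, and $\int G\,d\theta\lesssim y^{-\beta_1}$.

Finally, the term $\mathcal T$ is negligible. Indeed, if $\gamma_0\le-1/2$, then $0<\mu_0\le\mu_1-2/\kappa$. Hence $\beta_0<\beta_1$, and $\beta_\tip<\beta_1$ by Eq.~\eqref{eq:tipdiff} with $\mu_0$ in place of $\mu_0'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $q=2p$ we have $\gamma_0=-1/2$ at $t_2$ and $\mu_0=0$ at $t_3$. For $p\ge1/(2\kappa)$, a range that contains $t_3$, we have $\mu_1=-1/4$. For $p\le1/(2\kappa)$,
$$
\kappa(\mu_1-\mu_0)=1+\sqrt{1-2\kappa p}-\sqrt{(2+\kappa/2)^2-2\kappa p}
$$
is decreasing and less than $1$. It vanishes at $t_1=-(4+\kappa)^2(8+\kappa)/128<t_2$, and for $p\le t_1$ we have $\beta_\tip-\beta_1=\frac\kappa2(\gamma_0+\gamma_1)-1\ge\frac\kappa4$. Theorem~\ref{thm:main} now gives \emph{i)}.

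For $q=0$, the difference $\mu_1-\mu_0$ is increasing and is negative at $p=0$. Also $\mu_1>0$ for $p>(\kappa^2-16)/32\kappa$, and this number is less than $t_3$. Hence $\mu_1>\max(\mu_0,0)$ and $\gamma_0>0$ for $p>p^*$, which gives \emph{ii)}.
\end{proof}

\begin{remark}
For the bounded map and real exponents, Ref.~\cite{BDZ} shows that the spectrum $\beta_1$ of the `second tip' is always hidden by $\beta_\tip$. This fails for complex exponents. Let $a=0$, $q=2p$, and let $p\to\infty$ along the imaginary axis. Then $\mu_1\to\infty$, $\mu_1-\mu_0\to1/\kappa$ and $\beta_\tip-\beta_1\to(\kappa-6)(\kappa+2)/8\kappa$. For $\kappa<6$, the average spectrum of bounded whole-plane SLE is thus eventually equal to $\beta_1$.
\end{remark}

\section{The almost sure spectrum}\label{sec:as}

The upper bound in Theorem~\ref{thm:as} will follow from Theorem~\ref{thm:main}. For the lower bound we use the reverse chordal flow, with the time change and the change of measure of Lawler \cite{Law}. The second moment is truncated as in Berestycki's construction of multiplicative chaos \cite{Ber}. The main point is that while one point makes its closest approach to the driving function, a second point stays far from it.

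\subsection{One-point estimate}
Fix $p$ with $\mu_0>0$, and put
$$
\alpha=\alpha_0=\gamma+i\eta,\qquad k=2+\frac\kappa2,\qquad v=\kappa\mu_0=\frac k2-\kappa\gamma,\qquad\sigma=\frac v{1+v}.
$$
We have $p=k\alpha-\frac\kappa2\alpha^2$ and $\beta_0=\frac\kappa2|\alpha|^2$. Differentiating these relations gives
\begin{equation}\label{eq:I}
I=I(p):=\frac{d}{d\tau}\beta_0(\tau p)\Big|_{\tau=1}-\beta_0(p)=\frac\kappa2|\alpha|^2\,\Re\frac{k}{k-\kappa\alpha}.
\end{equation}

Let $g_t$ solve $\partial_tg_t=-2/(g_t-\sqrt\kappa B_t)$, $g_0(z)=z$, in the upper half-plane $\mathbb H$. In this subsection and the next, $1\le\Re z\le2$ and $y=\Im z=e^{-L}$, with $L$ large. Write $Z_t=X_t+iY_t=g_t(z)-\sqrt\kappa B_t$. Then $\partial_t\log g_t'=2/Z_t^2$ and $\partial_t\log Y_t=2/|Z_t|^2$. By It\^o's formula,
$$
M_t=\big|g_t'(z)^p(Z_t/z)^{2\alpha}\big|\,(Y_t/y)^{-\beta_0}
$$
is the exponential martingale $\mathcal E(N)$ of $N=-2\sqrt\kappa\int\Re(\alpha/Z)\,dB$.

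We use the clock $s=\log(Y_t/y)\in[0,L]$, for which $ds=2\,dt/|Z|^2$, and write $Z(s)$, $M(s)$ for the time-changed processes. As $d\langle N\rangle\le2\kappa|\alpha|^2ds$, the variable $M(L)$ is the density of a probability measure $\P_z$. Define $\omega$ by $\sinh\omega=X/Y$, so that $|Z(s)|=e^{s-L}\cosh\omega(s)$. By Girsanov's theorem, there is a $\P_z$-Brownian motion $W$ such that
$$
d\omega=\Big(-(1+v)\tanh\omega+\frac{\kappa\eta}{\cosh\omega}\Big)ds+\sqrt{\frac\kappa2}\,dW,\qquad
d\log M=\kappa J^2\,ds+\sqrt{2\kappa}\,J\,dW,
$$
where $J=\gamma\tanh\omega+\eta/\cosh\omega$.

The diffusion $\omega$ is positive recurrent. In the variable $\xi=\arctan\sinh\omega$, its invariant density is proportional to $e^{4\eta\xi}\cos^{c-1}\xi$, with $c=4(1+v)/\kappa$. Denote the invariant mean by $\langle\cdot\rangle_*$. Integrating the derivative of $e^{(4\eta+i)\xi}\cos^c\xi$ over $(-\pi/2,\pi/2)$, we find
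$$
\langle e^{2i\xi}\rangle_*=\frac{2-\kappa\bar\alpha}{k-\kappa\alpha},\qquad\text{whence}\qquad
\frac{1-v\langle e^{2i\xi}\rangle_*}{1+v}=\frac{\kappa\bar\alpha}{k-\kappa\alpha}.
$$
Since $2J^2=|\alpha|^2-\Re(\alpha^2e^{2i\xi})$ and $2\gamma^2=|\alpha|^2+\Re\alpha^2$, it follows that
\begin{equation}\label{eq:I2}
(1-\sigma)\kappa\gamma^2+\sigma\kappa\langle J^2\rangle_*=I .
\end{equation}

For real $n\in[0,L]$, put $s_n^-=(1-\sigma)n$ and $s_n^+=L-\sigma n$, so that $s_L^-=s_L^+$. Given $0<\varepsilon<\sigma/2$ and $K>0$, let $E_z$ be the event that, for all $n\in[0,L]$,
\begin{equation}\label{eq:good}
\big|\log|Z(s_n^\pm)|+\sigma n\big|\le K+\varepsilon n,\qquad
\log\frac{M(s_n^-)M(L)}{M(s_n^+)}\le K+(I+\varepsilon)n .
\end{equation}

\begin{lemma}\label{lem:one}
For each $\varepsilon$ there is $K$ such that $\P_z(E_z)\ge1/2$ for all large $L$.
\end{lemma}

\begin{proof}
Let $\varepsilon_1$ be small compared with $\varepsilon$. The constants in $O(\cdot)$ depend only on $\kappa$ and $p$. By the exponential martingale inequality, for $K_1$ large, with probability at least $9/10$ the martingale parts of $\omega$ and $\log M$ are bounded by $K_1+\varepsilon_1^2s$ for all $s$. We have $\omega(0)=L+O(1)$. While $\omega\ge\varepsilon_1L/2$, the two drifts are $-(1+v)$ and $\kappa\gamma^2$, up to $O(e^{-\varepsilon_1L/2})$. On this event and for large $L$, $\omega$ therefore stays above $\varepsilon_1L/2$ until $s_*=s^-_{(1-\varepsilon_1)L}$, and
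$$
\omega(s)=L-(1+v)s+O(K_1+\varepsilon_1^2s),\qquad\log M(s)=\kappa\gamma^2s+O(K_1+\varepsilon_1^2s),\qquad s\le s_* .
$$
In particular $0<\omega(s_*)\le2\varepsilon_1L$.

Take an independent stationary copy of $\omega$, and let $\omega$ follow it from their first meeting after $s_*$. Outside a compact set, the drift points to the origin and is bounded away from zero. So, with probability tending to $1$, $\omega$ reaches $0$ before $s_*+O(\varepsilon_1L)$. The further time until the meeting is finite, and its law does not depend on $L$. The coefficients being bounded, $\omega$ and $\log M$ vary by $O(\varepsilon_1L)$ over this window, again with probability tending to $1$. The window contains $s_n^\pm$ only for $n\ge(1-O(\varepsilon_1))L$.

Finally, apply the ergodic theorem to the stationary copy, backwards from $s=L$. For $K_1$ large, outside an event of probability $1/10$,
$$
|\omega(L-s)|\le K_1+\varepsilon_1s,\qquad\Big|\log\frac{M(L)}{M(L-s)}-\kappa\langle J^2\rangle_*\,s\Big|\le K_1+\varepsilon_1s
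$$
whenever $L-s$ is after the meeting. These estimates and Eq.~\eqref{eq:I2} give Eq.~\eqref{eq:good}.
\end{proof}

\subsection{Two-point estimate}
Quantities attached to a second point $z'$ are marked with a prime. In particular, $M'(L)$ is the martingale of $z'$ at the time when $Y'=1$.

\begin{lemma}\label{lem:two}
There is $c_0$, depending only on $\kappa$ and $p$, such that for $z'=z+e^{-j}$ with real $j\ge0$,
$$
\E\big[\one_{E_z}M(L)M'(L)\big]\lesssim e^{(I+c_0\varepsilon)j}.
$$
The implied constant may depend on $\varepsilon$ and $K$, but not on $z$, $j$ or $L$.
\end{lemma}

\begin{proof}
Let $n=\frac{\sigma+\varepsilon}{\sigma-\varepsilon}j+K_2$, where $K_2$ and $K_3$ are large constants chosen below. If $(1+\varepsilon)n>L-K_3$, it suffices to use $\E M'(L)=1$ and the bound $M(L)\le e^{K+(I+\varepsilon)L}$ on $E_z$. So assume that $(1+\varepsilon)n\le L-K_3$.

We work on $E_z$, in the clock of $z$. The difference $\Delta=Z'-Z$ satisfies
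\begin{equation}\label{eq:Delta}
\frac{d}{ds}\log\Delta=\frac{\bar Z}{Z'},\qquad\Delta(0)=e^{-j}.
\end{equation}

\emph{Step 1: the points separate before $s_n^-$.} For $l\le n$, Eq.~\eqref{eq:good} gives $Y/|Z|\le e^{K+(1+\varepsilon)l-L}$ at $s_l^-$. For $K_3$ large, both the maximum and the integral of $\arg Z$ over $[0,s_n^-]$ are thus at most $1/10$. As long as $|\arg\Delta|\le1/2$, we have $X'>0$ and $|Z'|\ge|Z|$. Hence $Y'\le Y$ and $0<\arg Z'\le\arg Z$. Then $|\Im(\bar Z/Z')|\le2\arg Z$, so that $|\arg\Delta|\le1/5$. These properties therefore hold on all of $[0,s_n^-]$, and there
$$
\max\Big(0,\ 1-\frac{|\Delta|}{|Z|}-2\arg Z\Big)\le\frac d{ds}\log|\Delta|\le1 .
$$
In particular, $|\Delta|$ is non-decreasing and at most $e^{s-j}$. Let $n_1=j/(1+\varepsilon)\le n$. For $l\le n_1$ we have $|\Delta|/|Z|\le e^{K+(1+\varepsilon)l-j}$ at $s_l^-$, so the integral of $|\Delta|/|Z|$ over $[0,s_{n_1}^-]$ is at most $e^K$. Consequently,
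$$
|\Delta(s_n^-)|\ge|\Delta(s_{n_1}^-)|\ge c_Ke^{(1-\sigma)n_1-j}\ge c_Ke^{-(\sigma+\varepsilon)j},
$$
with $c_K>0$ depending only on $K$. Put $\varrho=e^{K-(\sigma-\varepsilon)n}$ and $K_4=1/(\sigma-\varepsilon)$. Choosing $K_2$ large, we obtain $|\Delta(s_n^-)|\ge(3+2K_4)\varrho$.

\emph{Step 2: they stay apart until $s_n^+$.} On $[s_n^-,s_n^+]$, Eq.~\eqref{eq:good} gives $|Z|\le\varrho$ and $\int|Z|\,ds\le K_4\varrho$. While $|Z'|\ge\varrho$, Eq.~\eqref{eq:Delta} gives $|d\Delta/ds|\le2|Z|$. Hence $|\Delta|\ge3\varrho$ and $|Z'|\ge2\varrho$ throughout this interval.

\emph{Step 3: conclusion.} Let $\tilde N$ be the part of $N$ accumulated between the stopping times given by $s_n^-$ and $s_n^+$, and stop $N'$ when $Y'=1$. By Step 2, on $E_z$,
$$
|\langle\tilde N,N'\rangle_\infty|\le2\kappa|\alpha|^2\int_{s_n^-}^{s_n^+}\frac{|Z|}{|Z'|}\,ds\le\kappa|\alpha|^2K_4 .
$$
Together with Eq.~\eqref{eq:good}, this gives
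$$
\one_{E_z}M(L)M'(L)\le\one_{E_z}e^{K+(I+\varepsilon)n}\,\mathcal E(\tilde N)_\infty\,\mathcal E(N')_\infty\lesssim e^{(I+\varepsilon)n}\,\mathcal E(\tilde N+N')_\infty .
$$
The last factor has expectation at most $1$.
\end{proof}

\subsection{Back to the disc}

\begin{proposition}\label{pr:lower}
If $\mu_0>0$ and $I(p)<1$, then $\beta_f^\bulk(p)\ge\beta_0(p)$ almost surely.
\end{proposition}

\begin{proof}
Choose $\varepsilon$ with $I+c_0\varepsilon<1$, and let $S_L$ be the integral of $\one_{E_z}M(L)$ over $1\le\Re z\le2$. By Lemmas~\ref{lem:one} and \ref{lem:two}, $\E S_L\ge1/2$ and $\E S_L^2\lesssim1$. By the Paley--Zygmund inequality, $\P(S_L\ge1/4)$ is bounded below.

On $E_z$, the time $T=\frac12\int_0^L|Z|^2ds$ at which $Y=1$ is at most a constant $T_0$, and $1\le|Z_T|\le e^K$. After time $T$ we have $|\partial_t\log g_t'|\le2$. Hence $M(L)\asymp y^{\beta_0}|g_{T_0}'(z)^p|$ and $\Im g_{T_0}(z)\ge1$ on $E_z$. It follows that the event
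\begin{equation}\label{eq:event}
\limsup_{y\to0}\ y^{\beta_0}\int_\rho^{2\rho}\big|g'_{T_0\rho^2}(X+iy)^p\big|\,\one\{\Im g_{T_0\rho^2}(X+iy)\ge\rho\}\,dX>0
\end{equation}
has positive probability for $\rho=1$. By scaling, its probability does not depend on $\rho$. By Blumenthal's zero--one law, it almost surely occurs for infinitely many $\rho\in\{2^{-1},2^{-2},\dots\}$.

We transfer this to the radial flow by a standard change of coordinates (compare Ref.~\cite{RZ}). Up to a positive stopping time, $\varphi_t$ is analytic near $-1$. Let $h_0(z)=i(1-z)/(1+z)$, and let $h_t:\D\to\mathbb H$ be the M\"obius map for which $\tilde g_t=h_t\circ\varphi_t\circ h_0^{-1}$ is $\zeta+o(1)$ at infinity. It is determined by the $2$-jet of $\varphi_t$ at $-1$, so it is adapted and $C^1$ in $t$. The vector field generating $\tilde g_t$ is rational, tends to $0$ at infinity, and has a single simple pole, at $U_t=h_t(\lambda(t))$. Computing the residue gives
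$$
\partial_t\tilde g_t=-\frac{2|h_t'(\lambda(t))|^2}{\tilde g_t-U_t}.
$$
By It\^o's formula, in the time $\int|h_t'(\lambda(t))|^2dt$, the process $U$ is $\sqrt\kappa$ times a Brownian motion plus a drift that is bounded up to a positive stopping time. By Girsanov's theorem, Eq.~\eqref{eq:event} almost surely holds for $\tilde g$, for arbitrarily small $\rho$.

Fix such a small $\rho$, and let $t$ be the corresponding radial time. Consider the points $z=h_0^{-1}(X+iy)$, with $y$ small, that are counted in Eq.~\eqref{eq:event}. They stay away from $1$, and $\varphi_t$ maps them into a compact subset of $\D$. As $f=f_t\circ\varphi_t$, we have $\log f'(z)=\log\tilde g_t'(X+iy)+O(1)$ and $\log(f(z)/\varphi_t(z))=O(1)$. Also $\log(\varphi_t(z)/z)=O(1)$, because $\varphi_s(z)$ remains near $1$ for $s\le t$. So these points lie in some $\D_\delta$. Since $1-|z|\asymp y$, Koebe distortion allows us to move them radially to the circle $|z|=1-y$, at the cost of decreasing $\delta$.
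\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:as}]
The function $\beta_f^\bulk$ is convex by H\"older's inequality. It is Lipschitz because $|\log f'|\lesssim L$. So almost sure bounds for a countable dense set of exponents extend to all exponents at once.

\emph{Upper bound.} Choose $q$ such that $\mu_1<0$. On $\D_\delta$ we have $|f'^p|\asymp|f'^p(z/f)^q|$, so Theorem~\ref{thm:main} \emph{i)} gives $\E\int|f'^p|\one_{\D_\delta}d\theta\lesssim y^{-b(p)}$. Markov's inequality and the Borel--Cantelli lemma along $r=1-2^{-n}$, together with Koebe distortion, give $\beta_f^\bulk\le b$ almost surely. By distortion again, for small $\delta$ and $0<\tau\le1$, on the part of the circle $|z|=r$ lying in $\D_\delta$,
$$
|f'(z)^{\tau p}|\lesssim y^{-1}\int_0^{2\pi}|f'^{\tau p}|\,\one_{\D_{\delta/2}}\,d\theta\le y^{-1-b(\tau p)-o(1)} .
$$
Writing $|f'^p|=|f'^{\tau p}|\,|f'^{\tau p}|^{1/\tau-1}$, we obtain $\beta_f^\bulk(p)\le(1+b(\tau p))/\tau-1$.

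\emph{Lower bound.} By Proposition~\ref{pr:lower}, $\beta_f^\bulk=b=\beta_0$ on the open set $\mathcal S=\{\mu_0>0,\ I<1\}$, which contains $0$. This settles the case $p\in\mathcal S$. Otherwise, let $\tau p$, with $0<\tau\le1$, be the first point of the segment $[0,p]$ outside $\mathcal S$. Where $\mu_0=0$, we have $k-\kappa\alpha_0=\kappa\bar\alpha_0$, and Eq.~\eqref{eq:I} gives $I=(4+\kappa)^2/16\kappa\ge1$. By continuity, therefore, $I(\tau p)=1$ in all cases. By Eq.~\eqref{eq:I}, the convex function $t\mapsto\beta_f^\bulk(tp)$ then has left derivative $(1+b(\tau p))/\tau$ at $t=\tau$. Hence
$$
\beta_f^\bulk(p)\ge b(\tau p)+(1-\tau)\frac{1+b(\tau p)}\tau=\frac{1+b(\tau p)}{\tau}-1 .\qedhere
$$
\end{proof}

\end{document}
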